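\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ent}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

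\begin{abstract}
We study the tangents of metric measure spaces that satisfy the curvature-dimension condition $\CD(K,N)$, $N<\infty$, by perturbing their linear functions.
It is shown that, at almost every point, some tangent is covered by isometric copies of a normed space whose dimension is the analytic dimension of that tangent.
Nothing is assumed about the norm, the measure or the branching of geodesics.

Consequently the model purely unrectifiable spaces, the non-abelian Carnot groups, fail $\CD(K,N)$ for every biLipschitz equivalent distance and every measure.
Together with Bate's characterisation of rectifiability, this proves that pointwise Ahlfors regular $\CD(K,N)$ spaces with unique tangents are rectifiable, in every dimension.
\end{abstract}

\title[Unrectifiable tangents and curvature]{Purely unrectifiable tangents and the curvature-dimension condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

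\maketitle

\section{Introduction}

Recall that a subset of a metric space is \emph{$n$-rectifiable} if $\Hn$ almost all of it lies in countably many Lipschitz images of subsets of $\R^n$, and \emph{purely $n$-unrectifiable} if it meets every such image in an $\Hn$ null set.
Bate \cite{bate-perturb} proved that a purely $n$-unrectifiable set of finite measure and positive lower density is sent to a null set by a typical 1-Lipschitz map into Euclidean space.
From this he deduced that the rectifiability of a metric space can be read from its Gromov--Hausdorff tangents \cite{bate-tangents}.

To apply this criterion to a class of spaces, one has to rule out purely unrectifiable tangents.
The basic examples are the Carnot groups.
A non-abelian Carnot group of rank $k$ carries curves in $k$ independent directions, and yet it is purely $k$-unrectifiable \cite{ak,magnani}.
Moreover, Carnot groups are exactly what appears in a doubling geodesic space with unique tangents \cite{ledonne}.

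A central class in which the question is open is that of the $\CD(K,N)$ spaces of Lott--Villani \cite{lv} and Sturm \cite{sturm}.
These have Ricci curvature at least $K$ and dimension at most $N$ in a synthetic sense.
If the space is also infinitesimally Hilbertian, then it has Euclidean tangents \cite{gmr} and is rectifiable \cite{mn}.
Both results rest on Gigli's splitting theorem \cite{gigli}.
In a general $\CD(K,N)$ space this tool is missing: every finite dimensional normed space belongs to the class, so the Laplacian is non-linear and may be completely degenerate, and geodesics may branch.

The main result of this paper is a structure theorem that holds in the whole class.
Throughout, $K\in\R$ and $1<N<\infty$.

\begin{theorem}\label{thm:flats}
Let $(X,d,\m)$ be a $\CD(K,N)$ space.
For $\m$-a.e.\ $x\in X$ there exist a tangent $Y$ of $X$ at $x$, a finite dimensional normed space $V$ and a 1-Lipschitz $\phi\colon Y\to V$ such that:
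\begin{enumerate}
\item every Lipschitz function on $Y$ is differentiable almost everywhere with respect to $\phi$;
\item every point of $Y$ lies in the image of an isometric embedding $\iota\colon V\to Y$ with $\phi\circ\iota=\id$.
\end{enumerate}
\end{theorem}

Thus the $k=\dim V$ independent directions of $Y$ integrate to $k$-dimensional flats through every point.
This is the opposite of what happens in a Carnot group, and it has the following consequence.

\begin{theorem}\label{thm:carnot}
Let $M$ be a manifold with the Carnot--Carath\'eodory distance of a bracket generating family of smooth vector fields that span the tangent space at no point.
Then no non-empty open subset of a $\CD(K,N)$ space is biLipschitz equivalent to an open subset of $M$.

In particular, a non-abelian sub-Finsler Carnot group does not satisfy $\CD(K,N)$, whatever the norm and whatever the measure of full support.
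\end{theorem}

The failure of $\CD(K,N)$ was discovered by Juillet \cite{juillet} in the Heisenberg groups, and is known for all sub-Riemannian manifolds of this kind \cite{juillet2,rs,np}.
Magnabosco and Rossi \cite{mr} proved it for sub-Finsler manifolds with a smooth, strongly convex norm, and conjectured it for all sub-Finsler Carnot groups.
The first Heisenberg group with an arbitrary norm is treated in \cite{bmrt}.
Theorem \ref{thm:carnot} proves the conjecture, and also allows distances that are not sub-Finsler and measures that are singular.

We can now apply Bate's criterion.

\begin{theorem}\label{thm:rect}
Let $(X,d,\m)$ be a $\CD(K,N)$ space with a unique Gromov--Hausdorff tangent at $\m$-a.e.\ point.
Then this tangent is almost everywhere a finite dimensional normed space.
If in addition, for some $n>0$,
\begin{equation}\label{eq:density}\tag{$*$}
0<\liminf_{r\to0}\frac{\m(B(x,r))}{r^n}\leq\limsup_{r\to0}\frac{\m(B(x,r))}{r^n}<\infty\quad\text{for }\m\text{-a.e. }x,
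\end{equation}
then $n$ is an integer and $\m$ is concentrated on an $n$-rectifiable set.
\end{theorem}

Magnabosco, Mondino and Rossi \cite{mmr} proved this rectifiability statement for $n<5$, and the deduction of Theorem \ref{thm:rect} from the exclusion of Carnot tangents follows their strategy.
They also treated the non-collapsed case $n=N$, where the weaker measure contraction property is enough; in that case Li \cite{li} has removed the uniqueness assumption.
For $n<N$ the measure contraction property cannot suffice, since the Heisenberg group satisfies it \cite{juillet}.

Looking at large scales instead of small ones gives a version of the Cheeger--Gromoll theorem on fundamental groups.

\begin{theorem}\label{thm:groups}
A finitely generated group that is quasi-isometric to a $\CD(0,N)$ space is virtually abelian.
\end{theorem}

By \cite{ohta}, this applies to the fundamental group of a closed reversible Finsler manifold with $\operatorname{Ric}_N\geq0$.

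We emphasise what is not proved here.
We do not show that the tangent in Theorem \ref{thm:flats} consists of a single flat, and we do not settle the rectifiability of $\CD(K,N)$ spaces without the hypotheses of Theorem \ref{thm:rect}.

We summarise the proof of Theorem \ref{thm:flats}.
By iterating blow-ups, as in \cite{gmr}, we find a $\CD(0,N)$ tangent $Y$ with a global Cheeger chart $\phi\colon Y\to V$ whose coordinates are linear functions in the sense of \cite{cheeger}.
Let $\Psi=\|\cdot\|_*^2/2$ on $V^*$.
To each point of differentiability $\xi$ of $\Psi$ there corresponds a velocity $v=\nabla\Psi(\xi)$, and we construct a measure preserving map $T_v$ of $Y$ that lifts the translation by $v$.
It plays the role of the gradient flow of the Busemann function in \cite{gigli}.
The flats are obtained by showing that these maps commute.

The first step is to perturb the linear function $\xi\cdot\phi$.
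As in \cite{bate-perturb}, the perturbation is defined by an infimum and its size measures the presence of curves in certain directions.
We use one step of a minimising movement \cite{jko} to obtain a perturbation with a bounded discrete Laplacian, and then propagate this bound by an inequality of Heintze--Karcher type.
Related inequalities are known in essentially non-branching spaces \cite{ketterer} and in infinitesimally Hilbertian ones \cite{ms}; our proof needs neither assumption.
This is the only place where the curvature bound is used sharply.
The outcome is that a rearrangement of $Y$ along nearly straight paths stays close to $T_v$ (Proposition \ref{prop:stability}).

The second step is to perturb the direction $\xi$.
For an arbitrary norm, the Hessian of $\Psi$ is only a measure and may have rank one almost everywhere, so the first step does not give commutation at any single $\xi$.
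Instead we regard the commutator of $T_v$ with differentiation as a vector field on $V^*$.
Its variation is antisymmetric, whereas the Hessian of $\Psi$ is symmetric, and so the vector field is divergence free (Proposition \ref{prop:div}).
A Fourier transform argument then shows that it vanishes.

The paper is organised as follows.
Section \ref{s:charts} collects the known results that we need and produces the tangent $Y$.
Sections \ref{s:linear} and \ref{s:direction} contain the two steps just described.
In Section \ref{s:main} we construct the flats and prove the theorems above.

\subsection{Notation}
A metric measure space $(X,d,\m)$ is a complete and separable metric space with a Borel measure of full support that is finite on bounded sets.
We assume that $X$ has more than one point, all our results being trivial otherwise.
Balls $B(x,r)$ and neighbourhoods $B(A,r)$ are closed, and integrals are taken with respect to $\m$ unless another measure is shown.

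We write $\Lip f$ for the Lipschitz constant of $f$, $\Lip(f,x)$ for its pointwise Lipschitz constant and $\Lip_c(X)$ for the compactly supported Lipschitz functions.
For a normed space $V$, the dual norm is $\|\cdot\|_*$ and the pairing of $\xi\in V^*$ with $v\in V$ is $\xi\cdot v$.

A \emph{rearrangement} of $X$ is a Borel map $S\colon X\to X$ that preserves $\m$, is invertible up to null sets, and for which $d(x,Sx)$ is essentially bounded.
Rearrangements that agree almost everywhere are identified.

\section{Tangents and linear charts}\label{s:charts}

\subsection{The curvature-dimension condition}
For a probability measure $\mu=\rho\m+\mu^\perp$, with $\mu^\perp$ singular, put
\[\Ent(\mu)=\int\rho^{1-1/N}.\]
A space is $\CD(0,N)$ if, for any absolutely continuous probability measures $\mu_0,\mu_1$ of bounded support, there is a probability measure on constant speed geodesics $\gamma\colon[0,1]\to X$ for which the law of $(\gamma_0,\gamma_1)$ is an optimal coupling of $\mu_0,\mu_1$ for the cost $d^2$, and the laws $\mu_s$ of $\gamma_s$ satisfy
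\begin{equation}\label{eq:cd}
\Ent(\mu_s)\geq(1-s)\Ent(\mu_0)+s\Ent(\mu_1),\qquad 0\leq s\leq1,
\end{equation}
as well as the same inequality with any larger $N$.
This is Sturm's definition, which is implied by that of Lott and Villani.
For $K\neq0$ we refer to \cite{sturm}; that case enters only through the next theorem.

A \emph{tangent} of $X$ at $x$ is a pointed measured Gromov--Hausdorff limit of spaces $(X,d/r_j,\m/\m(B(x,r_j)),x)$ with $r_j\to0$.

\begin{theorem}[\cite{sturm,rajala,villani,gmr}]\label{thm:known}
Let $X$ be a $\CD(K,N)$ space.
\begin{enumerate}
\item $X$ is proper and geodesic, and locally $\m$ is doubling and supports a $(1,1)$-Poincar\'e inequality.
If $K=0$, these hold globally with constants depending only on $N$.
\item Tangents exist at every point and are $\CD(0,N)$.
If $K=0$, the same is true for limits with $r_j\to\infty$.
\item For $\m$-a.e.\ $x$, a tangent at any point of a tangent of $X$ at $x$ is again a tangent of $X$ at $x$.
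\end{enumerate}
\end{theorem}

In a $\CD(0,N)$ space, \eqref{eq:cd} also holds when $\mu_0$ is an arbitrary compactly supported probability measure.
Indeed, approximate the singular part of $\mu_0$ weakly by absolutely continuous measures, which does not decrease $\Ent(\mu_0)$.
Then pass to a limit of the measures on geodesics, using that $\Ent$ is weakly upper semicontinuous on a compact set.

\subsection{Linear charts}
A Lipschitz $f\colon X\to\R$ is \emph{differentiable} at $x$ with respect to a Lipschitz $\phi\colon X\to\R^k$ if there is a unique covector $Df(x)$ with
\[f(x')-f(x)=Df(x)\cdot(\phi(x')-\phi(x))+o(d(x,x')).\]
A $k$-dimensional \emph{chart} is a pair $(U,\phi)$, with $\m(U)>0$, such that every Lipschitz function is differentiable with respect to $\phi$ at almost every point of $U$.

\begin{theorem}[Cheeger {\cite[Sections 4, 6, 8, 10, 13]{cheeger}}, see also \cite{cks}]\label{thm:cheeger}
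Up to a null set, a $\CD(K,N)$ space is covered by countably many charts, of dimension at least one and at most a constant depending on $N$.

If $(U,\phi)$ is a $k$-dimensional chart then, for almost every $x\in U$, the formula $\|\xi\|_*=\Lip(\xi\cdot\phi,x)$ defines a norm.
Moreover, every tangent $Y$ at such an $x$ carries a map $\hat\phi\colon Y\to\R^k$, a blow-up of $\phi$, for which each $\ell=\xi\cdot\hat\phi$ has the following properties.
\begin{enumerate}
\item[(a)] $\ell$ is $\|\xi\|_*$-Lipschitz, and through each point of $Y$ there is an isometric copy of $\R$ along which $\ell$ increases at rate $\|\xi\|_*$.
\item[(b)] $\int\big(\Lip(\ell+f,\cdot)^2-\|\xi\|_*^2\big)\geq0$ for every $f\in\Lip_c(Y)$.
\end{enumerate}
\end{theorem}

\begin{definition}\label{def:linear}
Let $Y$ be a $\CD(0,N)$ space and $V$ a finite dimensional normed space.
A map $\phi\colon Y\to V$ is a \emph{linear chart} if:
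\begin{enumerate}
\item[(L1)] $\xi\cdot\phi$ satisfies (a) for every $\xi\in V^*$;
\item[(L2)] $(Y,\phi)$ is a chart;
\item[(L3)] $\int Df=0$ for every $f\in\Lip_c(Y)$.
\end{enumerate}
\end{definition}

Note that (L1) makes $\phi$ 1-Lipschitz and gives $\Lip(f,y)=\|Df(y)\|_*$ at every point of differentiability.
We write $D_vf=Df\cdot v$.

\begin{proposition}\label{prop:linear}
At almost every point, a $\CD(K,N)$ space has a tangent with a linear chart.
\end{proposition}

\begin{proof}
Let $x$ satisfy the conclusions of Theorem \ref{thm:known} (3) and Theorem \ref{thm:cheeger}.
Consider all tangents $Y$ at $x$ and all maps $\phi$ from $Y$ into a normed space $V$ such that each $\xi\cdot\phi$ satisfies (a) and (b).
By (a), $\Lip(\xi\cdot\phi,\cdot)=\|\xi\|_*$ everywhere.
So the derivative of $\phi$ in any chart of $Y$ has rank $\dim V$ almost everywhere.
In particular $\dim V$ is bounded, and we choose $(Y,\phi)$ with $k=\dim V$ maximal.

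If $Y$ had a chart of dimension greater than $k$, blowing up at a typical point of it would contradict maximality.
Therefore every chart of $Y$ has dimension $k$ and the derivative of $\phi$ in it is invertible almost everywhere.
This proves (L2).

Now (b) reads $\int(\|\xi+\eps Df\|_*^2-\|\xi\|_*^2)\geq0$ for all $\eps\in\R$.
Differentiating at $\eps=0$ shows that $\int Df$ annihilates the gradient of $\|\cdot\|_*^2$ at each of its points of differentiability.
These gradients span $V$, and (L3) follows.
\end{proof}

We will use differentiability in an integrated form.
For $g\in\Lip_c(Y)$ let
\[\omega_g(r)=\int\sup_{0<d(x,x')\leq r}\frac{|g(x')-g(x)-Dg(x)\cdot(\phi(x')-\phi(x))|}{d(x,x')}\,d\m(x).\]
This is non-decreasing in $r$, and $\omega_g(r)\to0$ as $r\to0$ by dominated convergence.
For rearrangements $S,S'$, a Borel set $A$ and $r>0$, splitting $A$ according to whether $d(S,S')\leq r$ gives
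\begin{multline}\label{eq:taylor}
\int_A\big|g\circ S'-g\circ S-(Dg\circ S)\cdot(\phi\circ S'-\phi\circ S)\big|\\
\leq r\omega_g(r)+2\Lip g\int_{A\cap\{d(S,S')>r\}}d(S,S').
\end{multline}

\section{Perturbing linear functions}\label{s:linear}

We fix the following notation for this section and the next.

\begin{notation}
Let $Y$ be a $\CD(0,N)$ space with a linear chart $\phi\colon Y\to V$, and let $k=\dim V$.
Put $\Psi=\|\cdot\|_*^2/2$ and let $\D\subset V^*$ be its set of points of differentiability.
For $\xi\in\D$ write $v(\xi)=\nabla\Psi(\xi)\in V$, and let $\E=v(\D)$.
The map $v$ is continuous on $\D$, $\|v(\xi)\|=\|\xi\|_*$, and $\E$ spans $V$ and is invariant under multiplication by real scalars.

For $\xi\in\D$ and $v=v(\xi)$ define
\[H(p)=\Psi(\xi+p)-\Psi(\xi)-p\cdot v\geq0,\qquad h(\xi,r)=\sup_{\|p\|_*\leq r}H(p),\]
so that $h(\xi,r)=h(-\xi,r)=o(r)$ as $r\to0$.
For $t>0$ and bounded $f$ define
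\begin{gather*}
c_t(x,y)=c^\xi_t(x,y)=\frac{d(x,y)^2}{2t}-\xi\cdot(\phi(y)-\phi(x))+t\Psi(\xi),\\
Q_tf(y)=\inf_{x\in Y}\big(f(x)+c_t(x,y)\big),\qquad Q_0f=f.
\end{gather*}
Finally, let $R_v=\{(x,y):\phi(y)-\phi(x)=v,\ d(x,y)=\|v\|\}$.
\end{notation}

Observe that $c_t(x,y)\geq(d(x,y)-t\|\xi\|_*)^2/2t\geq0$, and that $c_t$ vanishes exactly on $R_{tv}$.
By (L1), both projections of $R_{tv}$ are onto $Y$.
Also
\begin{equation}\label{eq:triangle}
c_{s+t}(x,y)\leq c_s(x,z)+c_t(z,y),
\end{equation}
with equality when $z$ divides a geodesic from $x$ to $y$ in the ratio $s:t$.
Hence $Q_{s+t}=Q_tQ_s$.

\subsection{Transport along lines}
We begin with the consequences of Definition \ref{def:linear} alone.

\begin{lemma}\label{lem:hj}
For $f\in\Lip_c(Y)$, the function $Q_tf(y)$ is Lipschitz and compactly supported on $[0,1]\times Y$.
Wherever $f$ is differentiable,
\[\lim_{t\downarrow0}\frac{Q_tf-f}{t}=-D_vf-H(Df).\]
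\end{lemma}

\begin{proof}
With $F=f+\xi\cdot\phi$ we have
\[Q_tf(y)=\inf_x\Big(F(x)+\frac{d(x,y)^2}{2t}\Big)-\xi\cdot\phi(y)+t\Psi(\xi).\]
The infimum is the usual Hopf--Lax semigroup of a Lipschitz function.
It is Lipschitz in $(t,y)$ and is attained within distance $2t\Lip F$ of $y$.
Far from the support of $f$ we therefore have $Q_tf(y)=\min_xc_t(x,y)=0$.

Let $f$ be differentiable at $y$ and put $p=\xi+Df(y)$.
Then $F(x)\geq F(y)-\|p\|_*d(x,y)+o(d(x,y))$, with equality along one half of the line that (L1) provides for $p$.
So the infimum equals $F(y)-t\Psi(p)+o(t)$.
\end{proof}

A \emph{$v$-solution} is a uniformly bounded family of functions $\rho_t$, $0\leq t\leq1$, continuous in $L^1_{\mathrm{loc}}$, such that
\[\frac{d}{dt}\int f\rho_t=\int(D_vf)\rho_t\qquad\text{for all }f\in\Lip_c(Y).\]
By (L3), constants are $v$-solutions.

\begin{lemma}\label{lem:coupling}
If $v\in\E$ and $\rho_t\geq0$ is a $v$-solution, then there is a Radon measure on $R_v$ with marginals $\rho_0\m$ and $\rho_1\m$.
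In particular, there is one with both marginals equal to $\m$.
\end{lemma}

\begin{proof}
For $f\in\Lip_c(Y)$, the continuous function $t\mapsto\int(Q_tf)\rho_t$ has right derivative $-\int H(DQ_tf)\rho_t\leq0$ at every $t$, by Lemma \ref{lem:hj} and the semigroup property.
Thus $\int(Q_1f)\rho_1\leq\int f\rho_0$.

Suppose that $f,g\in\Lip_c(Y)$ satisfy $g(y)\leq f(x)$ on $R_v$.
As $\eps\downarrow0$, the functions $Q_1(\eps f)/\eps$ are bounded, supported in a fixed compact set, and increase to
\[y\mapsto\min\{f(x):(x,y)\in R_v\}\geq g(y).\]
Hence $\int g\rho_1\leq\int f\rho_0$.
Consequently $\int f\rho_0-\int g\rho_1$ is a well defined positive linear functional of the function $f(x)-g(y)\in C_c(R_v)$.
Every element of $C_c(R_v)$ is dominated by a function of this form.
By the M.~Riesz extension theorem the functional extends to a positive one on $C_c(R_v)$, which is the required measure.
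\end{proof}

\subsection{A perturbation with bounded Laplacian}
Fix $\xi\in\D$, $\eps>0$, $0<s<1$, a ball $\Omega\subset Y$ and a Lipschitz $g\colon Y\to[-1,0]$ that vanishes outside $\Omega$.
Set
\[\Lambda=\frac1{s\eps}\int\big(2\eps g-Q_s(2\eps g)\big).\]
By Lemma \ref{lem:hj} and (L3),
\begin{equation}\label{eq:Lambda}
\Lambda\to\frac1\eps\int H(2\eps Dg)\qquad\text{as }s\to0.
\end{equation}
We replace $\eps g$ by a nearby function $u$.
The function $\sigma$ below should be thought of as the Laplacian of $\xi\cdot\phi+u$ at time step $s$.

\begin{lemma}\label{lem:perturb}
There is a lower semicontinuous $u\colon Y\to[-\eps,0]$, vanishing outside $\Omega$, such that the following hold for $\sigma=u/\eps-g\in[-1,1]$.
\begin{enumerate}
\item There is a measure $\pi$ concentrated on $\{(x,y)\in\Omega\times Y:u(x)+c_s(x,y)=Q_su(y)\}$ whose first marginal is $(1+s\sigma)\m\llcorner\Omega$ and whose second marginal agrees with $\m$ on $\{Q_su<0\}$.
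\item We have $\int|u|\sigma\geq0$ and $\eps^{-1}\int|u|\sigma+2\int\sigma^2\leq\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a measure $\pi$ on $\Omega\times Y$ admissible if its second marginal is at most $\m$ and its first marginal is $\rho\m$ with $\rho\in L^2(\Omega)$.
Choose an admissible $\pi$ that minimises
\[\int c_s\,d\pi+\eps\int_\Omega g\rho+\frac{\eps}{2s}\int_\Omega(\rho-1)^2.\]
It exists because a minimising sequence has $\rho$ bounded in $L^2$ and, as the sublevel sets of $c_s$ in $\Omega\times Y$ are compact, is tight.
On $\Omega$ put $\sigma=(\rho-1)/s$ and $u=\eps(g+\sigma)$, and let both be zero elsewhere.
Taking the first variation shows that $\pi$ minimises $\int(u(x)+c_s(x,y))\,d\pi'$ among admissible $\pi'$.

Define
\[w(y)=\min\Big\{0,\ \operatorname*{ess\,inf}_{x\in\Omega}\big(u(x)+c_s(x,y)\big)\Big\}.\]
Since $u$ is bounded below, $w$ is continuous with bounded support.
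By separability, for almost every $x\in\Omega$,
\begin{equation}\label{eq:w}
u(x)+c_s(x,y)\geq w(y)\qquad\text{for all }y\in Y.
\end{equation}
So $\int(u+c_s)\,d\pi'\geq\int w$ for every admissible $\pi'$.
This bound can be approached: divide $\{w<0\}$ into finitely many small sets $A_i$, and couple $\m\llcorner A_i$ with a multiple of $\m\llcorner F_i$, where $F_i$ is a set of positive measure on which the essential infimum is nearly attained for a point of $A_i$.
Therefore equality holds in \eqref{eq:w} $\pi$-almost everywhere, and the second marginal of $\pi$ agrees with $\m$ on $\{w<0\}$.

Next we bound $u$.
Almost everywhere on $\{\rho>0\}$, equality in \eqref{eq:w} gives $u\leq0$, while on $\Omega\cap\{\rho=0\}$ we have $u=\eps(g-1/s)<0$.
Let $Z=\{u<-\eps\}$.
By \eqref{eq:w} and a measure on $R_{sv}$ with both marginals $\m$, we have $\m(\{w<-\eps\})\geq\m(Z)$.
The measure $\pi$ couples all of $\{w<-\eps\}$ with points of $Z$, so $\int_Z\rho\geq\m(Z)$.
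But $\sigma<0$ on $Z$, and so $\m(Z)=0$.
Thus $-\eps\leq u\leq0$ and $\rho\geq1-s>0$ almost everywhere on $\Omega$.

It follows that $u(x)=\sup_y(w(y)-c_s(x,y))$ for almost every $x\in\Omega$, and we use this formula to define $u$ at every point of $\Omega$.
Then $u$ is lower semicontinuous on $Y$, takes values in $[-\eps,0]$ and satisfies $Q_su=w$.
This proves (1).

For (2), let $I=\int c_s\,d\pi\geq0$.
Using the measure on $R_{sv}$ once more,
\[\int u\geq\int Q_su=I+\int u+s\int u\sigma,\qquad\text{so}\qquad0\leq I\leq s\int|u|\sigma.\]
On the other hand $Q_s(2\eps g)\leq0$, and so
\[\int Q_s(2\eps g)\leq\int(2\eps g+c_s)\,d\pi=I+2\eps\int g+2s\int\eps g\sigma.\]
Substituting $\eps g=-|u|-\eps\sigma$ gives
\[-s\eps\Lambda\leq I-2s\int|u|\sigma-2s\eps\int\sigma^2\leq-s\int|u|\sigma-2s\eps\int\sigma^2.\qedhere\]
\end{proof}

The curvature bound carries this information from time $s$ to time $1$.

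\begin{lemma}\label{lem:hk}
For $u$ and $\sigma$ as in Lemma \ref{lem:perturb} and every $a<0$,
\begin{equation}\label{eq:hk}
\m(\{Q_1u\leq a\})\leq\int_{\{u\leq a\}}e^\sigma.
\end{equation}
Consequently $\int(u-Q_1u)\leq\eps\Lambda$.
\end{lemma}

\begin{proof}
The sets $B=\{Q_1u\leq a\}$ and $A=\{u\leq a\}\subset\Omega$ are compact.
We may suppose that $\m(B)>0$, and we let $\mu_1$ be the normalised restriction of $\m$ to $B$.
Call $(x,y)$ a \emph{contact pair} if $u(x)+c_1(x,y)=Q_1u(y)$.
Let $\mathcal P$ be the set of probability measures that can be coupled with $\mu_1$ along contact pairs.
It is non-empty by measurable selection, and its elements are supported in $A$.
Hence $M=\sup_{\mathcal P}\Ent$ is finite.

Let $\mu_0\in\mathcal P$.
The cost $c_1$ differs from $d^2/2$ by a function of $x$ plus a function of $y$, and $u(x)+c_1(x,y)\geq Q_1u(y)$ always.
So every optimal coupling of $\mu_0$ and $\mu_1$ is concentrated on contact pairs.
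Take a random geodesic $\gamma$ satisfying \eqref{eq:cd}.
By the equality case of \eqref{eq:triangle}, almost surely
\[Q_su(\gamma_s)+c_{1-s}(\gamma_s,\gamma_1)\leq u(\gamma_0)+c_1(\gamma_0,\gamma_1)=Q_1u(\gamma_1)<0.\]
In particular $\mu_s$ is concentrated on $\{Q_su<0\}$.
Moreover, by \eqref{eq:triangle}, if $x$ is any point with $u(x)+c_s(x,\gamma_s)=Q_su(\gamma_s)$, then $(x,\gamma_1)$ is a contact pair.

Write $\mu_s=\rho_s\m+\mu_s^\perp$.
When $\gamma_s$ lies in a fixed null set carrying $\mu_s^\perp$, keep the starting point $\gamma_0$.
Otherwise, replace it by a point chosen according to the disintegration of $\pi$ over its second variable at $\gamma_s$.
The law $\mu_0'$ of the new starting point belongs to $\mathcal P$.
The density $\rho_0'$ of its absolutely continuous part is at least $(1+s\sigma)\eta$, where $\eta(x)$ is the conditional expectation under $\pi$ of $\rho_s(y)$ given $x$.
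With $\theta=1-1/N$, Jensen's inequality gives
\[\Ent(\mu_s)=\int\rho_s(y)^\theta\,d\pi\leq\int_\Omega\eta^\theta(1+s\sigma)\leq\int(\rho_0')^\theta(1+s\sigma)^{1/N}\leq\int(\rho_0')^\theta\Big(1+\frac{s\sigma}N\Big).\]
By H\"older's inequality, the right hand side is
\[(1-s)\Ent(\mu_0')+s\int_A(\rho_0')^\theta\Big(1+\frac\sigma N\Big)\leq(1-s)M+s\Big(\int_Ae^\sigma\Big)^{1/N}.\]
By \eqref{eq:cd}, the left hand side is at least $(1-s)\Ent(\mu_0)+s\,\m(B)^{1/N}$.
Taking the supremum over $\mu_0\in\mathcal P$ and cancelling $(1-s)M$ proves \eqref{eq:hk}.

Finally, integrate \eqref{eq:hk} over $a<0$ and use $e^\sigma\leq1+\sigma+\sigma^2$ and Lemma \ref{lem:perturb} (2):
\[\int|Q_1u|\leq\int|u|+\int|u|\sigma+\eps\int\sigma^2\leq\int|u|+\eps\Lambda.\qedhere\]
\end{proof}

\subsection{Stability of translations}
We now deduce that nearly straight paths end close to straight ones.

\begin{proposition}\label{prop:stability}
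Let $\xi\in\D$ and $\delta>0$.
Let $\Pi$ be a measure on $Y^3$ whose three marginals are $\m$, such that
\[c_1(x,y)=0\quad\text{and}\quad c_1(x',y)\leq\delta\qquad\text{for }\Pi\text{-a.e. }(x,x',y).\]
Then, for every compact $A\subset Y$ and $\ell>0$,
\[\Pi(\{x'\in A,\ d(x,x')>\ell\})\leq C_N\,\m(B(A,\ell))\,\frac{h(\xi,32\delta/\ell)}{\delta}.\]
\end{proposition}

\begin{proof}
Fix $z\in A$.
Let $\Omega=B(z,\ell/2)$, let $g\colon Y\to[-1,0]$ be $4/\ell$-Lipschitz with $g=-1$ on $B(z,\ell/4)$ and $g=0$ outside $\Omega$, and let $\eps=4\delta$.
For $0<s<1$ take $u$ and $\sigma$ from Lemma \ref{lem:perturb}.

The function $u(x)-Q_1u(y)$ is non-negative $\Pi$-almost everywhere, and by Lemma \ref{lem:hk} its integral is at most $\eps\Lambda$.
Suppose that $x'\in B(z,\ell/4)$, $d(x,x')>\ell$ and $\sigma(x')\leq1/4$.
Then $u(x)=0$ and $Q_1u(y)\leq u(x')+\delta\leq-\eps/2$.
Therefore
\[\Pi(\{x'\in B(z,\ell/4),\ d(x,x')>\ell\})\leq2\Lambda+16\int\sigma^2\leq10\Lambda.\]
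By \eqref{eq:Lambda}, the limit of $\Lambda$ as $s\to0$ is at most $\m(\Omega)h(\xi,32\delta/\ell)/4\delta$.
Now sum over a maximal $\ell/4$-separated set of points $z\in A$.
The balls $\Omega$ have bounded overlap because $\m$ is doubling.
\end{proof}

\begin{corollary}\label{cor:flows}
For each $v\in\E$ there is exactly one measure on $R_v$ with both marginals $\m$, and it is carried by the graph of a rearrangement $T_v$.
These maps have the following properties.
\begin{enumerate}
\item $T_{sv}T_{tv}=T_{(s+t)v}$ for all $s,t\in\R$.
\item If $v_j\to v$ in $\E$, then $T_{v_j}\to T_v$ locally in measure.
\item Every $v$-solution satisfies $\rho_1=\rho_0\circ T_{-v}$.
\item If $\xi\in\D$ and a rearrangement $S$ satisfies $c_1^\xi(y,Sy)\leq\delta$ almost everywhere, then for compact $A$ and all $\ell>0$,
\begin{equation}\label{eq:stable}
\m(\{y\in A:d(Sy,T_{v(\xi)}y)>\ell\})\leq C\,\frac{h(\xi,32\delta/\ell)}\delta.
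\end{equation}
Here $C$ depends only on $Y$, $A$ and upper bounds for $\|\xi\|_*$ and $\delta$.
\end{enumerate}
\end{corollary}

\begin{proof}
Such measures exist by Lemma \ref{lem:coupling}.
Given two of them, glue them over the second variable, conditionally independently, to obtain $\Pi$.
Proposition \ref{prop:stability} applies with every $\delta>0$, and letting $\delta\to0$ shows that $x=x'$ almost everywhere.
So the measure is unique and $x$ is a function of $y$.
Since $c^{-\xi}_1(x,y)=c_1^\xi(y,x)$, the same holds with $x$ and $y$ exchanged.
This defines $T_v$ and shows that $T_{-v}=T_v^{-1}$.

For $s,t\geq0$ the graph of $T_{sv}T_{tv}$ lies in $R_{(s+t)v}$, so (1) follows from uniqueness.
For (2), any weak limit of the measures $(\id,T_{v_j})_\#\m$ lies on $R_v$ and has both marginals $\m$.
Hence these measures converge to $(\id,T_v)_\#\m$, which implies local convergence in measure.

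For (3) we may assume $0\leq\rho_t\leq1$.
The measures that Lemma \ref{lem:coupling} gives for $\rho_t$ and $1-\rho_t$ add up to $(\id,T_v)_\#\m$, so the first is carried by the graph of $T_v$.

For (4), apply Proposition \ref{prop:stability} with $-\xi$ to the law of $(T_vy,Sy,y)$.
Both maps move points by at most $\|\xi\|_*+\sqrt{2\delta}$, so only bounded $\ell$ matter.
\end{proof}

\section{Perturbing the direction}\label{s:direction}

In this section we prove that the maps $T_v$ commute.
For $f,g\in\Lip_c(Y)$ and $v\in\E$ define $\Gamma(v)\in V^*$ by
\begin{equation}\label{eq:Gamma}
\Gamma(v)=\int(g\circ T_v)\,Df+\int f\,(Dg\circ T_v)=\int(g\circ T_v)\,Df+\int(f\circ T_{-v})\,Dg.
\end{equation}
It measures the failure of $Dg\circ T_v$ to be the weak derivative of $g\circ T_v$.
By the second formula and Corollary \ref{cor:flows} (2), $\Gamma$ is bounded and continuous on $\E$.
Constants in this section may depend on $Y$, $V$, $f$, $g$ and on the bounded region of $V^*$ under consideration.

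For $v,v'$ in a bounded subset of $\E$ we have, uniformly as $\theta\downarrow0$,
\begin{equation}\label{eq:commutator}
\theta\,\Gamma(v)\cdot v'=\int\big(g\circ T_{\theta v'}T_v-g\circ T_vT_{\theta v'}\big)\,f\circ T_{\theta v'}+o(\theta).
\end{equation}
Indeed, the term containing $T_vT_{\theta v'}$ equals $\int(g\circ T_v)f$ by a change of variables.
In the other term, \eqref{eq:taylor} gives the expansions
\[g\circ T_{\theta v'}T_v=g\circ T_v+\theta(D_{v'}g)\circ T_v+o(\theta),\qquad f\circ T_{\theta v'}=f+\theta D_{v'}f+o(\theta)\]
in $L^1$.
Taking $v'=v$ in \eqref{eq:commutator} shows that
\begin{equation}\label{eq:radial}
\Gamma(v)\cdot v=0.
\end{equation}

\subsection{Properties of convex functions}
Fix linear coordinates on $V^*$ and let $\lambda=\Delta\Psi$, a non-negative Radon measure.
For $\xi\in\D$ put
\[\osc(\xi,r)=\sup\{\|v(\xi')-v(\xi)\|:\xi'\in\D,\ \|\xi'-\xi\|_*\leq r\}.\]
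We need the following standard facts.

First, the gradient of a convex function is bounded on a ball by a multiple of its mean on the doubled ball \cite[Section 6.3]{eg}.
Apply this to $\Psi$ minus a linear function, and use the Poincar\'e inequality and $|D^2\Psi|\leq C\lambda$.
This gives
\begin{equation}\label{eq:osc}
\osc(\xi,r)\leq Cr^{1-k}\lambda(B(\xi,Cr)).
\end{equation}
Hence, for any ball $B\subset V^*$ and $r\leq1$,
\begin{equation}\label{eq:osc-int}
\int_B\osc(\xi,r)\,d\xi\leq Cr.
\end{equation}
Integrating the gradient along segments, we also have $h(\xi,r)\leq r\osc(\xi,r)$.

Secondly, the points where $\dim\partial\Psi\geq2$ form an $\mathcal H^{k-1}$ null set \cite{aac}, and locally $\lambda(B(\xi,r))\leq Cr^{k-1}$.
So $\partial\Psi(\xi_0)$ is a point or a segment for $\lambda$-a.e.\ $\xi_0$.

Thirdly, suppose that $\partial\Psi(\xi_0)=[a,b]$ with $a\neq b$.
Then the norm is constant on $[a,b]$ and, as $\tau\downarrow0$,
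\begin{equation}\label{eq:kink}
\Psi(\xi_0+\tau\eta)=\Psi(\xi_0)+\tau\max\{\eta\cdot a,\eta\cdot b\}+o(\tau)
\end{equation}
locally uniformly in $\eta$.
Consequently $v(\xi_0+\tau\eta)$, where defined, tends to $a$ locally uniformly on $\{\eta\cdot(a-b)>0\}$ and to $b$ locally uniformly on $\{\eta\cdot(a-b)<0\}$.

\subsection{The commutator is divergence free}
We treat small and large variations of $v(\xi)$ separately.
For $v\in\E$ define the antisymmetric bilinear form
\[\mathcal B_v(w,w')=\int\big((D_wg\circ T_v)\,D_{w'}f-(D_{w'}g\circ T_v)\,D_wf\big).\]

\begin{lemma}\label{lem:small}
Let $\xi,\xi'\in\D$ with $\|\xi'-\xi\|_*\leq\tau\leq1$, and write $v=v(\xi)$, $v'=v(\xi')$ and $\alpha=\osc(\xi,\tau)$.
For every integer $J\geq0$,
\[\|\Gamma(v')-\Gamma(v)-\mathcal B_v(v'-v,\cdot)\|_*\leq C2^J\alpha\,\omega(2^{J+5}\alpha)+C\sum_{j\geq J}\osc(\xi,2^{-j}\tau),\]
where $\omega=\omega_f+\omega_g$.
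\end{lemma}

\begin{proof}
We may assume $\alpha>0$.
Since $\|v'\|^2/2=\xi'\cdot v'-\Psi(\xi')$, the convexity of $\Psi$ gives
\[c_1^\xi(y,T_{v'}y)=(\xi'-\xi)\cdot v'+\Psi(\xi)-\Psi(\xi')\leq(\xi'-\xi)\cdot(v'-v)\leq\tau\alpha.\]
Let $A$ be a compact set containing the supports of $f$ and $g$.
Apply \eqref{eq:stable} with $\delta=\tau\alpha$ and $\ell=2^{j+5}\alpha$ to obtain
\[\m(A\cap\{d(T_v,T_{v'})>2^{j+5}\alpha\})\leq C\,\frac{h(\xi,2^{-j}\tau)}{\tau\alpha}\leq C\,\frac{\osc(\xi,2^{-j}\tau)}{2^j\alpha}.\]
Summing over dyadic ranges,
\[\int_{A\cap\{d(T_v,T_{v'})>2^{J+5}\alpha\}}d(T_v,T_{v'})\leq C\sum_{j\geq J}\osc(\xi,2^{-j}\tau).\]
By \eqref{eq:taylor} with $r=2^{J+5}\alpha$, the $L^1(A)$ norm of
\[g\circ T_{v'}-g\circ T_v-(D_{v'-v}g)\circ T_v\]
is bounded by the right hand side of the statement.
Using $-\xi$ and $-\xi'$, so is that of $f\circ T_{-v'}-f\circ T_{-v}+(D_{v'-v}f)\circ T_{-v}$.
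Insert both expansions in the second formula of \eqref{eq:Gamma} and change variables in the last term.
\end{proof}

\begin{lemma}\label{lem:large}
Suppose that $\partial\Psi(\xi_0)=[a,b]$ with $a\neq b$.
Then $\Gamma(v)$ has limits $\Gamma_a$ and $\Gamma_b$ as $v\in\E$ tends to $a$ and to $b$, and
\[\Gamma_a\cdot(a-b)=\Gamma_b\cdot(a-b)=0.\]
\end{lemma}

\begin{proof}
Fix a compact $A\subset Y$, $0<\theta<1$ and $\beta>0$, and put $\ell=128\|a-b\|\theta$.
We claim that there is a $\xi\in\D$ such that, for all $v,v'\in\E$ sufficiently close to $a,b$ respectively, each of the maps $S=T_{\theta v'}T_v$ and $S=T_vT_{\theta v'}$ satisfies
\begin{equation}\label{eq:claim}
\m(\{y\in A:d(Sy,T_{v(\xi)}y)>\ell\})\leq\beta.
\end{equation}

Let $\xi_1=(1+\theta)\xi_0$, so that $\partial\Psi(\xi_1)=(1+\theta)[a,b]$ contains $z=a+\theta b$.
Choose $\eta\in V^*$ with $\eta\cdot(a-b)=1$ and, for small $\tau>0$, a point $\xi=\xi_1+\tau\eta+o(\tau)$ of $\D$.
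We have
\[c_1^\xi(y,Sy)\leq\tfrac12(\|v\|+\theta\|v'\|)^2-\xi\cdot(v+\theta v')+\Psi(\xi).\]
As $v\to a$ and $v'\to b$, the right hand side tends to
\[\tfrac12\|z\|^2-\xi\cdot z+\Psi(\xi)=\Psi(\xi)-\Psi(\xi_1)-(\xi-\xi_1)\cdot z=\tau\theta+o(\tau),\]
where we used \eqref{eq:kink} at $\xi_1$.
So \eqref{eq:stable} applies with $\delta=2\tau\theta$, once $\tau$ is small and $v,v'$ are close enough to $a,b$.
Here $32\delta/\ell=\tau/(2\|a-b\|)$.
Every $\xi'$ within this distance of $\xi$ has $(\xi'-\xi_1)\cdot(a-b)\geq\tau/2-o(\tau)$.
Hence $\osc(\xi,32\delta/\ell)\to0$ and $h(\xi,32\delta/\ell)=o(\tau)$ as $\tau\to0$.
Choosing $\tau$ small enough proves the claim.

The map $T_{\theta v'}$ moves points by $\theta\|v'\|$.
So \eqref{eq:claim} shows that any two maps $T_v$ with $v$ close to $a$ are within $C\theta$ of each other on $A$, outside a set of measure $2\beta$.
That is, $T_v$ is locally Cauchy in measure as $v\to a$.
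The same applies to $T_{-v}$, and so $\Gamma_a$ exists by \eqref{eq:Gamma}.

Now let $A$ contain a large enough neighbourhood of the support of $f$.
The two maps $S$ have the same composition with $\phi$ and, by \eqref{eq:claim}, are within $2\ell$ of each other on $A$ outside a set of measure $2\beta$.
Thus \eqref{eq:commutator} and \eqref{eq:taylor} give
\[\theta\,|\Gamma_a\cdot b|\leq C\ell\,\omega_g(2\ell)+C\beta+o(\theta).\]
Letting $\beta\to0$ and then $\theta\to0$ yields $\Gamma_a\cdot b=0$, and \eqref{eq:radial} gives $\Gamma_a\cdot a=0$.
The argument for $b$ is identical.
\end{proof}

\begin{proposition}\label{prop:div}
The vector field $W(\xi)=\Gamma(v(\xi))$ on $V^*$ is divergence free in the sense of distributions.
\end{proposition}

\begin{proof}
Let $\kappa$ be a smooth probability density supported in the unit ball of $V^*$, and let $W_\tau$ be the convolution of $W$ with its rescaling $\kappa_\tau$.
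Then
\begin{equation}\label{eq:moll}
\tau\dv W_\tau(\xi)=\int W(\xi-\tau\eta)\cdot\nabla\kappa(\eta)\,d\eta.
\end{equation}
It suffices to show that $\int_B|\dv W_\tau|\,d\xi\to0$ for each ball $B\subset V^*$.
Fix $\beta>0$ and let $E_\tau=\{\xi\in B\cap\D:\osc(\xi,\tau)>\beta\}$.

First let $\xi\in(B\cap\D)\setminus E_\tau$, and apply Lemma \ref{lem:small} with $\xi'=\xi-\tau\eta$ inside \eqref{eq:moll}.
The constant $\Gamma(v(\xi))$ contributes nothing, since $\int\nabla\kappa=0$.
Neither does $\mathcal B_{v(\xi)}$, because it is antisymmetric while
\[\int\big(v(\xi-\tau\eta)-v(\xi)\big)\otimes\nabla\kappa(\eta)\,d\eta=\tau D^2(\Psi*\kappa_\tau)(\xi)\]
is symmetric.
Only the error term remains, and by \eqref{eq:osc-int},
\begin{equation}\label{eq:small-part}
\int_{B\setminus E_\tau}|\dv W_\tau|\,d\xi\leq C2^J\omega(2^{J+5}\beta)+C2^{-J}.
\end{equation}

On $E_\tau$, inequality \eqref{eq:osc} gives $1\leq C\beta^{-1}\tau^{1-k}\lambda(B(\xi,C\tau))$.
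By Fubini's theorem, for a slightly larger ball $B'$,
\[\int_{E_\tau}|\dv W_\tau|\,d\xi\leq\frac C\beta\int_{B'}\sup\big\{\tau|\dv W_\tau(\xi)|:\xi\in E_\tau\cap B(\xi_0,C\tau)\big\}\,d\lambda(\xi_0),\]
where the supremum of the empty set is zero.
The integrand is bounded by \eqref{eq:moll}, and we claim that it tends to zero $\lambda$-almost everywhere.

If $\partial\Psi(\xi_0)$ is a point, then $E_\tau\cap B(\xi_0,C\tau)$ is empty for small $\tau$.
If it is a segment $[a,b]$, consider $\xi=\xi_0+\tau\zeta_\tau$ along a sequence $\tau\to0$ for which $\zeta_\tau\to\zeta$.
By Lemma \ref{lem:large} and dominated convergence, \eqref{eq:moll} tends to
\[(\Gamma_a-\Gamma_b)\cdot\int_{\{(\zeta-\eta)\cdot(a-b)>0\}}\nabla\kappa(\eta)\,d\eta.\]
The integral is a multiple of $a-b$, the normal of the half space.
So the limit is zero by Lemma \ref{lem:large}, and the claim follows.

Therefore the integral over $E_\tau$ tends to zero as $\tau\to0$.
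We conclude by letting $\beta\to0$ and then $J\to\infty$ in \eqref{eq:small-part}.
\end{proof}

\subsection{The translations commute}

\begin{lemma}\label{lem:zero}
For all $f,g\in\Lip_c(Y)$, $\Gamma$ vanishes on $\E$.
\end{lemma}

\begin{proof}
Let $F\in C^1_c(\R)$ and $w\in V$.
Since $W$ is bounded, Proposition \ref{prop:div} may be tested against the compactly supported Lipschitz function $(\xi\cdot w)F(\Psi(\xi))$.
Its gradient is $F(\Psi)w+(\xi\cdot w)F'(\Psi)v(\xi)$, so \eqref{eq:radial} gives
\begin{equation}\label{eq:mean}
\int F(\Psi(\xi))\,\Gamma(v(\xi))\,d\xi=0.
\end{equation}
By bilinearity, this also holds for complex valued $f$ and $g$.

For $\zeta\in V^*$, replace $g$ by $ge^{i\zeta\cdot\phi}$ and $f$ by $fe^{-i\zeta\cdot\phi}$.
Since $\phi\circ T_v=\phi+v$, the two terms in which the exponentials are differentiated cancel, and $\Gamma(v)$ is multiplied by $e^{i\zeta\cdot v}$.
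Let $\nu$ be the image of Lebesgue measure under $\xi\mapsto v(\xi)$.
As $\Psi(\xi)=\|v(\xi)\|^2/2$, \eqref{eq:mean} says that the finite measure $F(\|v\|^2/2)\Gamma(v)\,d\nu(v)$ has vanishing Fourier transform.
Hence $\Gamma(v(\xi))=0$ for almost every $\xi$, and by continuity for every $\xi\in\D$.
\end{proof}

\begin{theorem}\label{thm:commute}
For all $v,w\in\E$ we have $T_vT_w=T_wT_v$.
\end{theorem}

\begin{proof}
Let $g\in\Lip_c(Y)$, $G=g\circ T_w$ and $G'=(D_vg)\circ T_w$.
By Lemma \ref{lem:zero}, $\int GD_vf=-\int G'f$ for all $f\in\Lip_c(Y)$.
By \eqref{eq:taylor} and Corollary \ref{cor:flows} (1) and (2), $G'\circ T_{-tv}$ is a $v$-solution.
These two facts show that
\[\rho_t=G-\int_0^tG'\circ T_{-rv}\,dr\]
is a $v$-solution.
Indeed,
\[\frac d{dt}\int f\rho_t=-\int f\,(G'\circ T_{-tv})=-\int fG'-\int_0^t\int(D_vf)(G'\circ T_{-rv})\,dr=\int(D_vf)\rho_t.\]
By Corollary \ref{cor:flows} (3), $\rho_1=G\circ T_{-v}$, and so
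\[|g\circ T_w-g\circ T_wT_{-v}|\leq\|G'\|_\infty\leq\|v\|\Lip g\quad\text{almost everywhere.}\]
Applying this to a countable family of truncated distance functions gives $d(T_wT_{-v}y,T_wy)\leq\|v\|$ for almost every $y$.
The values of $\phi$ at these two points differ by $v$.
So the graph of the rearrangement $T_wT_vT_{-w}$ lies in $R_v$, and by uniqueness this map is $T_v$.
\end{proof}

\section{Flats, Carnot groups and rectifiability}\label{s:main}

We now prove the theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:flats}]
Take the tangent $Y$ and the linear chart $\phi\colon Y\to V$ of Proposition \ref{prop:linear}.
The first conclusion is (L2).

Choose a basis $e_1,\dots,e_k\in\E$ of $V$ and, for $w=\sum w_ie_i$, define
\[S_w=T_{w_1e_1}\cdots T_{w_ke_k}.\]
By Theorem \ref{thm:commute}, $S_wS_{w'}=S_{w+w'}$.
Also $\phi\circ S_w=\phi+w$ and $d(y,S_wy)\leq C\|w\|$.
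For $g\in\Lip_c(Y)$, applying \eqref{eq:taylor} to each step of a telescoping sum gives
\[\Big\|g\circ S_w-g-\frac1n\sum_{j=0}^{n-1}(D_wg)\circ S_{jw/n}\Big\|_{L^1}\leq C\|w\|\,\omega_g(C\|w\|/n)\to0\]
as $n\to\infty$.
Hence $|g\circ S_w-g|\leq\|w\|\Lip g$ almost everywhere, and therefore $d(y,S_wy)\leq\|w\|$ almost everywhere.

Since $\phi$ is 1-Lipschitz, it follows that for almost every $y$,
\[d(S_wy,S_{w'}y)=\|w-w'\|\]
for all $w,w'$ with rational coordinates.
So $\phi(y)+w\mapsto S_wy$ extends to an isometric embedding $\iota\colon V\to Y$ with $\phi\circ\iota=\id$ and $\iota(\phi(y))=y$.
Such points $y$ are dense and $Y$ is proper, so the Arzel\`a--Ascoli theorem gives the embedding through every point.
\end{proof}

\begin{lemma}\label{lem:carnot}
If a tangent $Y$ as in Theorem \ref{thm:flats} is biLipschitz equivalent to a Carnot group $\G$, then $\G$ is abelian.
\end{lemma}

\begin{proof}
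Let $r$ be the dimension of the first layer of $\G$, and regard the abelianisation $P\colon\G\to\R^r$ as a Lipschitz map on $Y$.
Moving along horizontal lines shows that $\Lip(\zeta\cdot P,y)>0$ for every $\zeta\neq0$ and every $y$.
Thus, at a point where $P$ is differentiable with respect to $\phi$, its derivative maps $V$ onto $\R^r$.
Hence $k=\dim V\geq r$.

On the other hand, $\R^k$ embeds biLipschitzly into $\G$.
By Pansu's differentiation theorem \cite{pansu}, the first layer of $\G$ contains a $k$-dimensional abelian subalgebra.
This must be the whole first layer, which generates the Lie algebra.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:carnot}]
The regular points of the family of vector fields form an open and dense subset of $M$.
At each of them the tangent of $M$ is a Carnot group of dimension $\dim M$ whose first layer is the span of the vector fields \cite{bellaiche}, and so it is not abelian.
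A biLipschitz equivalence as in the statement would give a non-empty open subset of a $\CD(K,N)$ space at each point of which every tangent is biLipschitz equivalent to a non-abelian Carnot group.
This set has positive measure, contradicting Theorem \ref{thm:flats} and Lemma \ref{lem:carnot}.
\end{proof}

For rectifiability we use two further results.
The second is a special case of \cite[Theorem 1.1]{bate-tangents}.

\begin{theorem}[Le Donne \cite{ledonne}]\label{thm:ledonne}
If a geodesic metric space with a locally doubling measure has a unique tangent almost everywhere, then this tangent is almost everywhere a Carnot group with a left invariant sub-Finsler distance.
\end{theorem}

\begin{theorem}[Bate \cite{bate-tangents}]\label{thm:bate}
Let $E$ be a Borel subset of a complete metric space with $\Hn(E)<\infty$ and positive lower $n$-density $\Hn$-almost everywhere.
Suppose that, for $\Hn$-a.e.\ $x\in E$, the Gromov--Hausdorff distance between $E\cap B(x,r)$ and the ball of radius $r$ in some $n$-dimensional normed space, depending on $x$, is $o(r)$ as $r\to0$.
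Then $E$ is $n$-rectifiable.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:rect}]
By Theorem \ref{thm:ledonne}, Theorem \ref{thm:flats} and Lemma \ref{lem:carnot}, the tangent at almost every $x$ is an abelian sub-Finsler Carnot group, that is, a normed space $V_x$.

Assume \eqref{eq:density}.
Then almost all of $X$ is covered by bounded Borel sets $E_j$, $j\in\mathbb N$, such that
\[r^n/j\leq\m(B(x,r))\leq jr^n\qquad\text{for }x\in E_j,\ 0<r<1/j.\]
On $E_j$ the measures $\m$ and $\Hn$ are comparable, so $\Hn(E_j)<\infty$.
Almost every $x\in E_j$ is a density point of $E_j$, because $\m$ is locally doubling.
At such a point $E_j$ has positive lower density and $E_j\cap B(x,r)$ is $o(r)$-dense in $B(x,r)$.
Thus $E_j\cap B(x,r)$ is within Gromov--Hausdorff distance $o(r)$ of the ball of radius $r$ in $V_x$.

For fixed $0<\delta<1$ and small $r$, a maximal $\delta r$-separated subset of $E_j\cap B(x,r)$ has cardinality comparable to $\delta^{-n}$, with constants independent of $\delta$.
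Passing to the limit gives $\dim V_x=n$.
So $n$ is an integer, and each $E_j$ is $n$-rectifiable by Theorem \ref{thm:bate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
A $\CD(0,N)$ space $X$ is doubling, so a finitely generated group quasi-isometric to it has polynomial growth.
By Gromov's theorem \cite{gromov}, the group is virtually nilpotent.
By Pansu's theorem \cite{pansu83}, its asymptotic cone is a Carnot group $\G$, which is abelian only if the group is virtually abelian.
A limit of rescalings of $X$ with $r_j\to\infty$ is a $\CD(0,N)$ space that is biLipschitz equivalent to $\G$.
Theorem \ref{thm:carnot} shows that $\G$ is abelian.
\end{proof}

\end{document}
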